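\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{note}[thm]{Notation}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title[Rationality over the affine line]{Variation of rationality in a smooth family over the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14E08, 14D06, Secondary 14D07, 14G05, 14J45}
\keywords{Rationality, degenerations, sextic del Pezzo fibrations, $R$-equivalence, Weil restriction}

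\begin{abstract}
Hassett, Pirutka and Tschinkel showed that a smooth family of complex projective varieties can have both rational and irrational fibers. In this article we show that this happens even for families over the affine line, where the Hodge structure cannot vary. We construct a smooth projective morphism to $\A^1$ with a rational fiber, whose very general fiber is not retract rational. Along the way we obtain, over a non-closed field, a smooth projective family of threefolds over the affine line having both a rational fiber and fibers without rational points.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are complex unless another ground field is named, and all fields have characteristic zero. For a proper scheme $Y$ over a field $\kappa$, \emph{$R$-equivalence} is the equivalence relation on $Y(\kappa)$ generated by $f(0)\sim f(\infty)$ for $\kappa$-morphisms $f:\PP^1\to Y$. A smooth projective variety $Y$ is \emph{universally $R$-trivial} if $Y(\kappa)$ is a single class for every field $\kappa\supset\C$. One has
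\[\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow\text{universally $R$-trivial},\]
and the last property is equivalent to $\A^1$-connectedness \cite[Theorems 2.3.6 and 2.4.3]{AM}.

In 2016, Hassett, Pirutka and Tschinkel \cite{HPT} found a smooth family of fourfolds whose very general member is not stably rational, and whose members along certain Noether--Lefschetz loci are rational. Schreieder \cite{Sch} gave further families of this kind. Stable rationality also varies in families of threefolds \cite{HKT}, and even among smooth cubic threefolds \cite{EGS,TZ}. In the opposite direction, Nicaise--Shinder \cite{NS} and Kontsevich--Tschinkel \cite{KT} proved that stable rationality and rationality are preserved under smooth specialization.

Families that are smooth over the whole affine line are much more rigid. Their Hodge structures are constant, by the theorem of the fixed part \cite{De}. If the fibers have good minimal models, such a family is birationally isotrivial, by Viehweg and Zuo \cite{VZ}. It is then natural to ask whether rationality, or at least $\A^1$-connectedness, is constant in every smooth projective family over $\A^1$. To our knowledge this question has remained open. The answer is negative:

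\begin{thm}[See Theorem \ref{main}]\label{intro1}
There is a smooth projective morphism $\mc{Y}\to\A^1$ with rationally connected fibers such that
\begin{enumerate}
\item the fiber $\mc{Y}_0$ is rational,
\item for all but countably many $t$, the fiber $\mc{Y}_t$ is not universally $R$-trivial, hence neither stably rational nor retract rational,
\item for every $t$, parallel transport $H^*(\mc{Y}_0,\mathbb{Z})\to H^*(\mc{Y}_t,\mathbb{Z})$ is an isomorphism of rings and of Hodge structures.
\end{enumerate}
\end{thm}

In particular, a smooth projective family over $\A^1$ need not be an $\A^1$-$h$-cobordism in the sense of Asok and Morel \cite{AM}.

The strategy of \cite{HPT} is not available here. There the special fibers become rational by acquiring a Hodge class, which (3) forbids. We use instead threefolds over a function field which always carry a zero-cycle of degree one, but only sometimes a rational point. The first step is the following statement.

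\begin{thm}[See Theorem \ref{surface}]\label{intro2}
There are a complex surface $S$ and a smooth projective family of threefolds $X_t$ over the affine line $\A^1_{\C(S)}$, such that $X_0$ is rational over $\C(S)$, while $X_t$ has no $\C(S)$-point for all but countably many $t\in\C$.
\end{thm}

The threefolds are sextic del Pezzo fibrations over $\PP^1$. Such a fibration determines a double cover and a triple cover of the base, and Kuznetsov \cite{Ku} showed that its total space is smooth exactly when both covers are. One can therefore translate one cover past the other without creating singularities. We prove rationality by realizing the anticanonical model of $X_0$ as a degeneration of prime Fano threefolds of genus $7$, to which a criterion of Kuznetsov and Prokhorov \cite{KP} applies. The absence of points is read off from the degeneration at $t=\infty$. It has two components, one obstructed at the prime $2$ and the other at the prime $3$. Geometrically rational varieties of index one without points go back to Colliot-Th\'el\`ene and Coray \cite{CTC}.

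The second step is to pass from $\C(S)$ to $\C$ without losing smoothness. We spread the family out over $S$ so that its singularities do not change with $t$. We then take a Weil restriction to $\PP^2$ and pull it back to a rational threefold. Irrationality follows from one more degeneration, by the specialization of $R$-equivalence of Koll\'ar \cite{Ko} and Madore \cite{Mad} (see also \cite{A1}). The fibers we obtain have large dimension, and our argument does not give a family over $\PP^1$.

The sections are arranged as follows. In \S\ref{sec2} we study the threefolds. In \S\ref{sec3} we spread them out and prove Theorem \ref{intro2}. In \S\ref{sec4} we prove Theorem \ref{intro1}. The underlying family of del Pezzo surfaces is constructed in Appendix \ref{app}.

\section{Sextic del Pezzo fibrations over a non-closed field}\label{sec2}

In this section we twist the family of Appendix \ref{app} and restrict it to curves of bidegree $(1,1)$. We compute degrees of closed points (Lemma \ref{degrees}) and give a sufficient condition for rationality (Proposition \ref{rational}).

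\begin{note}\label{twist}
Let $(z,w):X\to P\times P'$ be the family of Proposition \ref{family}. Here $P$ and $P'$ are projective lines, with four and six \emph{critical values} respectively. The group $G=G_2\times G_3$ of order $6$ acts on $X$. It acts on $P$ through a faithful action of $G_2$, and on $P'$ through a faithful action of $G_3$. Set
\[K:=\C(P\times P')\quad\text{and}\quad k:=K^G.\]
The field $k$ is purely transcendental of degree two over $\C$. For a projective $G$-variety $Z$, denote by $Z_k:=(Z\times\Spec K)/G$ its twisted form. For a subgroup $G'\subset G$, the $K^{G'}$-points of $Z_k$ are the $G'$-equivariant rational maps $P\times P'\dashrightarrow Z$.

The two projections thus define $k$-points of $P_k$ and $P'_k$. They are not critical values. We identify $P_k$ and $P'_k$ with $\PP^1_k$ so that both points become $\infty$, and obtain
\[(z,w):X_k\to\PP^1_k\times\PP^1_k.\]
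By a \emph{graph} over a field $k'\supset k$ we mean the graph $\Gamma\subset\PP^1_{k'}\times\PP^1_{k'}$ of an automorphism of $\PP^1_{k'}$. We denote its preimage by $X_\Gamma$.
\end{note}

\subsection{Smoothness and closed points}

\begin{lem}\label{smooth}
For every graph $\Gamma$, the threefold $X_\Gamma$ is smooth and geometrically integral, with Euler number $2$.
\end{lem}

\begin{proof}
We may work over $\C$. Both projections of $\Gamma$ are \'etale. Hence, in the coordinates of Proposition \ref{family}(1), the equation of $X_\Gamma$ expresses $y_4$ as a function of $y_1,y_2,y_3$. So $X_\Gamma$ is smooth. The fibers of $X_\Gamma\to\Gamma$ are integral and have $4+6$ nodes in total. The Euler number is therefore $2\cdot6-10$.
\end{proof}

\begin{lem}\label{degrees}
The following hold.
\begin{enumerate}
\item Every closed point of $X_k$ with $z=\infty$ has degree divisible by $3$.
\item Every closed point of $X_k$ with $w=\infty$ has even degree.
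\item For every graph $\Gamma$ over $k$, the threefold $X_\Gamma$ has a closed point of degree dividing $2$ and a closed point of degree dividing $3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Set $k_1:=\C(\Pic^3\times P')^{G_3}$, a finite extension of $k$, and let $M$ be the generic point of $\Pic^3$. By Proposition \ref{family}(3), over $k_1$ the fiber $z=\infty$ maps to the Severi--Brauer surface obtained by twisting $|M|^\vee$ by $G_3$. Suppose that the fiber has a closed point of degree prime to $3$. Then this surface is split, and so is its dual. We get a $G_3$-equivariant rational map
\[\Pic^3\times P'\dashrightarrow\Sym^3E\]
over $\Pic^3$. It is defined at the generic point of the divisor $\Pic^3\times\{p\}$, where $p\in P'$ is a fixed point of $G_3$. Its restriction to this divisor is a rational section of $\Sym^3E\to\Pic^3$ consisting of $G_3$-invariant divisors. But the invariant divisors are the $G_3$-orbits. They form the irreducible curve $E/G_3$, which has degree $3$ over $\Pic^3$. This is a contradiction.

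(2) The argument is the same, with the field $\C(P\times\Pic^2)^{G_2}$ and the conic obtained by twisting $|F|^\vee$. The $G_2$-invariant divisors of degree two form the curve $E/G_2$, which has degree $2$ over $\Pic^2$.

(3) Fix a non-critical point $p\in P(\C)$. The general fiber of $z^{-1}(p)/G_3\to P'/G_3$ is a rational surface, so this morphism has a section \cite{GHS}. Hence $z^{-1}(p)\to P'$ has a $G_3$-equivariant section. After twisting, it becomes a section of $X_k$ over the line $\{p\}\times\PP^1$, defined over the quadratic extension $K^{G_3}$ of $k$. This line meets $\Gamma$ in a $K^{G_3}$-point, so $X_\Gamma(K^{G_3})\neq\emptyset$. Exchanging the two factors gives a point over the cubic extension $K^{G_2}$.
\end{proof}

\subsection{Degeneration of Fano threefolds}
We use the following three results.

\smallskip
(A) A smooth Fano threefold over a field $\kappa$, of geometric Picard number one and with $(-K)^3=12$, is $\kappa$-rational if it has a $\kappa$-point \cite[Theorem 1.1(ii)]{KP}.

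(B) There are five families of smooth Fano threefolds with $(-K)^3=12$. Their pairs (Picard number, $h^{1,2}$) are $(1,7)$, $(2,6)$, $(2,9)$, $(3,8)$ and $(9,0)$ \cite[Chapter 12]{IP}. Only the first has Euler number $-10$.

(C) Let $\mc{V}$ be regular, flat and projective over $\kappa[[\tau]]$, with special fiber a union of two smooth divisors $V_1,V_2$ meeting transversally. Then the element
\[[V_1]+[V_2]-[(V_1\cap V_2)\times\A^1]\]
of the free abelian group on $\kappa$-birational types equals $[\PP^n]$ whenever the generic fiber is birational to $\PP^n$ over $\kappa((\tau))$ \cite[\S3]{KT}.

\begin{prop}\label{rational}
Let $\Gamma$ be a graph over a field $k'\supset k$. If $X_\Gamma$ has a $k'$-point, then it is $k'$-rational.
\end{prop}

\begin{proof}
Let $D$ be the genus one curve $E_k\otimes_kk'$. By Proposition \ref{family}(2), $X_\Gamma$ contains the divisor $\mc{D}=D\times\Gamma$. If the given point lies on $\mc{D}$, then $X_\Gamma\to\Gamma\cong\PP^1_{k'}$ has a section. A smooth sextic del Pezzo surface with a rational point is rational \cite[\S29]{Man}, so we are done. Assume from now on that the point is not on $\mc{D}$.

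\emph{Step 1: the anticanonical model.} Let $\Phi$ be the class of a fiber of $X_\Gamma\to\Gamma$. The class $K_{X_\Gamma}+\mc{D}$ is trivial on the fibers, hence a multiple of $\Phi$. Adjunction on $\mc{D}$ gives
\[-K_{X_\Gamma}=\mc{D}+2\Phi.\]
The normal bundle of $\mc{D}$ has degree $-2$ on the rulings $\{e\}\times\Gamma$. So $-K_{X_\Gamma}|_{\mc{D}}$ is the pull-back of a class of degree $6$ on $D$. A curve not contained in $\mc{D}$ has positive anticanonical degree: either it meets $\Phi$ positively, or it lies in a fiber, where $-K_{X_\Gamma}$ is ample. Hence $-K_{X_\Gamma}$ is nef, it vanishes exactly on the rulings of $\mc{D}$, and
\[(-K_{X_\Gamma})^3=K_{X_\Gamma}^2\cdot\mc{D}+2K_{X_\Gamma}^2\cdot\Phi=12.\]
Let $X_\Gamma\to V$ be the morphism to the anticanonical model. It contracts $\mc{D}$ onto $D$ and is an isomorphism elsewhere. As it contracts a smooth family of $(-2)$-curves, $V$ has transversal $A_1$-singularities along $D$, and $X_\Gamma$ is the blow-up of $V$ along $D$.

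\emph{Step 2: a smoothing.} The sheaf $T^1:=\mc{E}xt^1(\Omega_V,\mo_V)$ is a line bundle on $D$. Let $N$ be the normal bundle of $D$ in $V$, which has rank three. The transversal quadratic form $\Sym^2N\to T^1$ is non-degenerate, so $2\deg N=3\deg T^1$. Adjunction gives
\[-6=\deg\omega_V|_D=\deg T^1-\deg N.\]
Thus $\deg T^1=12$ and $H^1(T^1)=0$.

The tangent sheaf of $V$ is $T_V=\Omega_V^{[2]}\otimes\omega_V^{-1}$. Since $\omega_V^{-1}$ is ample, Kodaira--Akizuki--Nakano vanishing for varieties with quotient singularities gives $H^2(T_V)=0$ (see \cite[Chapter 7]{PS}). As $V$ has hypersurface singularities, the local-to-global spectral sequence now shows that $\Ext^2(\Omega_V,\mo_V)=0$, and that $\Ext^1(\Omega_V,\mo_V)\to H^0(T^1)$ is surjective.

Choose $q\in H^0(T^1)$ over $k'$ with twelve simple zeros. It is induced by a formal deformation of $V$ over $k'[[s]]$, which is algebraizable because $\omega_V^{-1}$ is ample. At a geometric point of $D$, this deformation has a formal equation
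\[xy-u^2=s\,f(v,s),\]
where $v$ is a coordinate on $D$ and $f(v,0)$ is a local expression of $q$.

\emph{Step 3: a semistable model.} Put $s=\tau^2$ and blow up $D=\{x=y=u=\tau=0\}$. Call the result $\mc{V}$. In the charts of $\tau$, $x$ and $u$, its equations are
\[x'y'-u'^2=f,\qquad y'-u'^2=\tau'^2f,\qquad x'y'-1=\tau'^2f,\]
with $\tau=x\tau'$ in the second chart and $\tau=u\tau'$ in the third. The chart of $y$ is like that of $x$. Since $q$ has simple zeros, $\mc{V}$ is regular. Its special fiber is the reduced transversal union of $X_\Gamma$ and a smooth threefold $Q$, meeting along $\mc{D}$. Here $Q\to D$ is a quadric surface bundle whose singular fibers are twelve cones.

The generic fiber of $\mc{V}$ is thus a smooth Fano threefold of degree $12$. By Lemma \ref{smooth}, its Euler number is
\[\chi(X_\Gamma\setminus\mc{D})+\chi(Q\setminus\mc{D})=2-12=-10.\]
By (B) it has geometric Picard number one. The given point lifts to a $k'((\tau))$-point by Hensel's lemma. So the generic fiber is rational by (A), and (C) gives
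\[[X_\Gamma]+[Q]-[\mc{D}\times\A^1]=[\PP^3].\]
Finally $Q\to D$ has a section, because $Q$ contains $\mc{D}\cong D\times\PP^1$. Therefore $Q$ and $\mc{D}\times\A^1$ are both birational to $D\times\PP^2$, and $[X_\Gamma]=[\PP^3]$.
\end{proof}

\section{An equisingular family over a surface}\label{sec3}

In this section we let the graph $\Gamma$ move by translations, and spread the resulting threefolds out over a projective surface. We keep the notation of \S\ref{sec2}. The coordinate on $\A^1$ is always called $t$.

\begin{note}\label{admissible}
Let $S$ be a smooth projective surface. We call a projective morphism $\mc{X}\to S\times\A^1$ \emph{admissible} if there are a dense open set $S^\circ\subset S$ and a finite set $T\subset S\setminus S^\circ$ such that
\begin{enumerate}
\item the morphism is smooth with geometrically integral fibers over $S^\circ\times\A^1$,
\item near every point of $\mc{X}$ there is a $\C$-derivation $\theta$ of $\mo_{\mc{X}}$ with $\theta(t)=1$,
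\item near every point not lying over $T$, one can choose $\theta$ to be $\mo_S$-linear.
\end{enumerate}
The scheme $\mc{X}$ may be reducible or non-reduced. As $\theta$ varies, the functions $\theta(t)$ form a coherent ideal. So (2) and (3) can be checked on completed local rings. We will also use that derivations lift locally along smooth morphisms.
\end{note}

Let $\Pi$ be a projective plane with function field $k$. Choose an integral projective variety $\ov{X}$ over $\Pi\times\PP^1\times\PP^1$ whose generic fiber over $\Pi$ is $X_k$. Choose a non-zero form $b$ on $\Pi$ with the following two properties. Over $\Pi_b:=\{b\neq0\}$, the morphism $\ov{X}\to\Pi\times\PP^1\times\PP^1$ is, \'etale locally on $\Pi_b$, the constant family $X\to P\times P'$. Moreover, $\infty$ is not a critical value of $z$ or $w$ at any point of $\Pi_b$. Write $z=z_1/z_0$ and $w=w_1/w_0$.

\begin{prop}\label{plane}
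There are linear forms $\alpha_0,\delta_0$ and non-zero forms $\beta_0,\rho$ of some degree $m$ on $\Pi$ such that the subscheme $\mc{X}_\Pi\subset\ov{X}\times\A^1$ defined by
\begin{equation}\label{eq}
\alpha_0^m\,z_1w_0+(\beta_0+t\rho)\,z_0w_0-\delta_0^m\,z_0w_1=0
\end{equation}
is admissible over $\Pi\times\A^1$, with $T\subset\Pi_b$.
\end{prop}

\begin{proof}
\emph{Step 1: the universal equation.} Let $A:=\A^3\setminus\{0\}$, with coordinates $\alpha,\beta,\delta$. Let $\mc{U}\subset\ov{X}\times A$ be the preimage of the family of curves
\[\alpha z_1w_0+\beta z_0w_0-\delta z_0w_1=0.\]
This curve is a graph if $\alpha\delta\neq0$. Otherwise it is one of
\[\{z=\infty\}\cup\{w=\beta/\delta\},\qquad\{z=-\beta/\alpha\}\cup\{w=\infty\},\qquad\{z=\infty\}\cup\{w=\infty\},\]
according as only $\alpha$, only $\delta$, or both vanish. Consider the closed subset of $\Pi_b\times A$ where one of these lines lies over a critical value, and let $Z$ be its closure in $\Pi\times A$. Then $Z\subset\{\alpha\delta=0\}$. The set $Z/\mathbb{G}_m\subset\Pi\times\PP^2$ is a union of surfaces dominating $\Pi$, so it has finite fibers over all but finitely many points of $\Pi$.

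Let $\mc{I}\subset\mo_{\mc{U}}$ be the coherent ideal of the functions $\theta(\beta)$, where $\theta$ runs over the local derivations of $\mo_{\mc{U}}$ that kill $\mo_\Pi$, $\alpha$ and $\delta$. We claim that $\mc{I}$ is the unit ideal over $(\Pi_b\times A)\setminus Z$.

Above a smooth point of the curve, $\mc{U}\to\Pi\times A$ is smooth by Proposition \ref{family}(1), and the claim is clear. Above a node, neither $z$ nor $w$ is critical, so $\mc{U}$ is smooth over the family of curves. In the three cases above, this family has the local equations
\[z^{-1}(\delta w-\beta)=\alpha,\qquad w^{-1}(\alpha z+\beta)=\delta,\qquad(\beta z^{-1}+\alpha)(\beta w^{-1}-\delta)=-\alpha\delta.\]
In each case the two factors on the left are relative coordinates on $\PP^1\times\PP^1$, and the right side does not involve $\beta$. So $\partial/\partial\beta$ lifts, which proves the claim.

By the Nullstellensatz there is an $N$ such that $b^N$ is locally a section of $\mc{I}$ over $(\Pi\times A)\setminus Z$.

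\emph{Step 2: choice of the forms.} Take general linear forms $\alpha_0,\delta_0$, and put
\[\rho:=\alpha_0\delta_0b^N,\qquad m:=\deg\rho.\]
Let $\beta_0$ be a general form of degree $m$. Locally on $\Pi$, after dehomogenizing, $\mc{X}_\Pi$ is the pull-back of $\mc{U}$ under the map $\Pi\times\A^1\to\Pi\times A$ given by
\begin{equation}\label{sub}
\alpha=\alpha_0^m,\qquad\beta=\beta_0+t\rho,\qquad\delta=\delta_0^m.
\end{equation}
Since $\rho$ vanishes on the two lines $\alpha_0\delta_0=0$, the preimage of $Z$ has the form $T\times\A^1$, for a closed subset $T$ of these lines. The fibers of $Z/\mathbb{G}_m$ over the lines are finite and $\beta_0$ is general. So $T$ avoids the finitely many points of the lines where $b=0$. It also avoids the point $\alpha_0=\delta_0=0$ of $\Pi_b$. Thus $T$ is a finite subset of $\Pi_b$.

Condition (1) holds over $\{\rho\neq0\}$ by Lemma \ref{smooth}. Away from $T$, take $\theta$ as in Step 1 with $\theta(\beta)=b^N$. Then $\partial/\partial t+\alpha_0\delta_0\,\theta$ is $\mo_\Pi$-linear and preserves the equations \eqref{sub}. This gives (3).

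\emph{Step 3: the points over $T$.} By symmetry we need only treat the points over
\[\Lambda:=\{\alpha_0=0,\ b\delta_0\neq0\}.\]
Write \eqref{eq} as
\[z_0\,\psi=\alpha_0^mz_1w_0,\quad\text{where}\quad\psi:=\delta_0^mw_1-(\beta_0+t\rho)w_0.\]
Over $\Lambda$, the section $\psi$ does not depend on $t$, and it is a general member of a base point free linear system. By Bertini's theorem it cuts out a smooth divisor on each of the smooth varieties $\ov{X}|_\Lambda$ and $\ov{X}|_\Lambda\cap\{z_0=0\}$.

Hence $\mc{X}_\Pi\to\A^1$ is smooth at the points over $\Lambda$ where only one of $z_0,\psi$ vanishes. Where both vanish, we may set $z_1=w_0=1$. There $z_0,\psi,\alpha_0,t$ are part of a coordinate system on $\ov{X}\times\A^1$, and the equation $z_0\psi=\alpha_0^m$ does not involve the coordinate $t$. This gives (2).
\end{proof}

We next pass to a cover of $\Pi$ on which the fiber $t=0$ has a section. The following lemma ensures that the fiber $t=\infty$ does not acquire one.

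\begin{lem}\label{bertini}
Let $Z\subset\PP^N$ be an integral projective variety and $R\to Z$ a projective morphism. Let $Z_0\subset Z$ be an integral subvariety of positive dimension and codimension $r$, not contained in the singular locus of $Z$. Assume that some $r$ forms of degree $d$ generate the ideal of $Z_0$ at its generic point, which is true for large $d$. If $R$ has no rational section over $Z_0$, then it has none over the intersection of $Z$ with $r$ very general hypersurfaces of degree $d$.
\end{lem}

\begin{proof}
Rational sections over such intersections are parametrized by countably many subvarieties of relative Hilbert schemes. Suppose that one of these dominates the space of $r$-tuples of forms. Then there is a smooth pointed curve $(C,0)$ mapping to this space, with $0$ going to the given tuple, such that the generic fiber of the induced family $\mc{Z}\to C$ is integral and $R$ has a rational section over it. The morphism $\mc{Z}\to C$ is smooth at the generic point of $Z_0$. So the local ring of $\mc{Z}$ there is a discrete valuation ring with residue field $\C(Z_0)$. By the valuative criterion, $R$ has a rational section over $Z_0$, a contradiction.
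\end{proof}

\begin{thm}\label{surface}
There are a smooth projective surface $S$ and an admissible morphism $\mc{X}\to S\times\A^1$ with the following properties, where $X_t$ denotes the threefold over $\C(S)$ that is the generic fiber over $S\times\{t\}$:
\begin{enumerate}
\item $X_0$ is rational over $\C(S)$,
\item $X_t(\C(S))=\emptyset$ for all but countably many $t\in\C$.
\end{enumerate}
\end{thm}

\begin{proof}
Equation \eqref{eq} with $t=0$ defines a graph $\Gamma$ over $k$. Let $Z$ be the closure of $X_\Gamma$ in $\ov{X}$. Over $\Pi_b$, the morphism $Z\to\Pi$ is flat with reduced three-dimensional fibers. Let $S_0\subset Z$ be the intersection of $Z$ with three very general hypersurfaces of large degree. It is an integral surface. It meets the finitely many fibers over $T$ transversally at smooth points, so it is \'etale over a neighborhood of $T$.

Let $S\to S_0$ be a resolution that is an isomorphism over the smooth locus, and set $\mc{X}:=\mc{X}_\Pi\times_\Pi S$. All derivations pull back along \'etale morphisms, and $\mo_\Pi$-linear ones pull back along any base change. So $\mc{X}$ is admissible.

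The inclusion $S_0\subset Z$ is a $\C(S)$-point of $X_0$. Hence (1) follows from Proposition \ref{rational}.

For (2), we apply Lemma \ref{bertini} twice. First let $R$ be the pull-back of $\ov{X}\cap\{z=\infty\}\to\Pi$ to $Z$, and let $Z_0$ be the closure of a closed point of $X_\Gamma$ of degree dividing $2$. Then use $\ov{X}\cap\{w=\infty\}$ and a closed point of degree dividing $3$. In both cases the hypothesis holds by Lemma \ref{degrees}. We conclude that
\begin{equation}\label{nopoint}
X_k\text{ has no $\C(S)$-point with }z_0w_0=0.
\end{equation}
Suppose that $X_t$ has a $\C(S)$-point for uncountably many $t$. The Hilbert scheme has countably many components, so there is a smooth projective curve $C$, finite over the $t$-line, such that $X_k$ has a $\C(S\times C)$-point satisfying \eqref{eq}. Specialize this point along the divisor $S\times\{p\}$, where $p\in C$ is a pole of $t$. Dividing \eqref{eq} by $t$, we obtain a $\C(S)$-point of $X_k$ with $\rho z_0w_0=0$. This contradicts \eqref{nopoint}.
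\end{proof}

\section{Weil restriction and the main theorem}\label{sec4}

In this section we turn the family of Theorem \ref{surface} into a smooth family of complex varieties (Proposition \ref{model}), and show that its very general fiber is irrational (Theorem \ref{main}).

\begin{note}\label{weil}
Let $\mc{X}\to S\times\A^1$ be as in Theorem \ref{surface}, with $S^\circ$ and $T$ as in Notation \ref{admissible}. Let $\pi:S\to\PP^2$ be a general linear projection, of degree $n$. The fiber of $\pi$ through a point $h\in T$ is cut out by a general subspace of codimension two through $h$. So it is reduced, and its points other than $h$ lie in $S^\circ$. Fix a dense open set $O\subset\PP^2$ over which $\pi$ is \'etale and such that $\pi^{-1}(O)\subset S^\circ$.

Let $W$ be the $n$-fold fiber power of $\mc{X}$ over $\PP^2\times\A^1$. Let $W^\circ\subset W$ be the open set of points over $O$ whose $n$ images in $S$ are distinct. The quotient by the symmetric group,
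\[R^\circ:=W^\circ/\mathfrak{S}_n\to O\times\A^1,\]
is smooth and projective with geometrically integral fibers. The generic fiber of $R^\circ_t\to O$ is the Weil restriction of $X_t$ from $\C(S)$ to $\C(\PP^2)$.

Let $k_0\subset\C$ be a countable field over which all of this is defined. We choose a linear coordinate system on $\PP^2$, with affine coordinates $u=(u_1,u_2)$, a polynomial $\sigma(x_1,x_2,x_3)$ of degree four, and a number $\varepsilon$. We take all the coefficients involved to be algebraically independent over $k_0$. Consider the dominant rational map
\begin{equation}\label{phi}
\varphi:\A^3\dashrightarrow\PP^2,\qquad u=\lambda\cdot(x_1,x_2),\quad\text{where}\quad\lambda:=\frac{\sigma}{\sigma+\varepsilon}.
\end{equation}
Let $B$ be a smooth projective compactification of $\A^3\setminus\{\sigma+\varepsilon=0\}$ on which $\varphi$ is a morphism, defined over the field generated by $\varepsilon$ and the coefficients of $\sigma$. The coordinate system is generic over this field. So, by generic smoothness, $\varphi:B\to\PP^2$ is smooth over the finite set $\pi(T)$. Note also that the origin $u=0$ lies in $O$.
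\end{note}

\begin{prop}\label{model}
There is a smooth projective morphism $\mc{Y}\to\A^1$ such that, for every $t$, the fiber $\mc{Y}_t$ contains $R^\circ_t\times_{\PP^2}B$ as a dense open set.
\end{prop}

\begin{proof}
Let $W'$ be the reduced closure of the open set $W^\circ\times_{\PP^2}B$ in $W\times_{\PP^2}B$. We claim that, near each point of $W'$, the scheme $W\times_{\PP^2}B$ has a derivation $\theta$ with $\theta(t)=1$.

Suppose first that the point does not lie over $\pi(T)$. Then each of the $n$ factors $\mc{X}$ has a local $\mo_{\PP^2}$-linear derivation extending $\partial/\partial t$, and so does $B\times\A^1$. Together they define $\theta$.

Suppose now that the point lies over $\pi(h)$ with $h\in T$. As $\pi$ is \'etale over $\pi(h)$, the $n$ images of the point in $S$ are still distinct. One of them is $h$, and the others lie in $S^\circ$. The factors corresponding to the others, as well as $B\times\A^1$, are smooth over $\PP^2\times\A^1$ there. So the projection from $W\times_{\PP^2}B$ to the remaining factor $\mc{X}$ is smooth at our point, and we can lift a derivation from that factor. This proves the claim.

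In characteristic zero, derivations preserve minimal primes \cite{Se2}. Since $W'$ is a union of irreducible components, these derivations restrict to $W'$. So on any $\mathfrak{S}_n$-invariant affine open subset of $W'$, the ideal of the values $\theta(t)$ is the unit ideal. Averaging, we get local derivations with $\theta(t)=1$ on the integral variety $W'/\mathfrak{S}_n$.

Let $\mc{Y}$ be the functorial resolution of the normalization of $W'/\mathfrak{S}_n$. Derivations extend to the normalization \cite{Se1} and lift to the functorial resolution \cite[\S4]{GKK}. Hence $t$ has no critical point on $\mc{Y}$, that is, $\mc{Y}\to\A^1$ is smooth. The variety $\mc{Y}$ contains the smooth variety $R^\circ\times_{\PP^2}B$ as a dense open set, and the fibers of the latter over $\A^1$ are non-empty and irreducible. So the general fiber of $\mc{Y}\to\A^1$ is connected. Therefore all fibers are irreducible, and the statement follows.
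\end{proof}

We recall the specialization of $R$-equivalence, with its short proof.

\begin{lem}[\cite{Ko,Mad}]\label{special}
Let $\mc{Z}$ be a projective scheme over $\kappa[[s]]$. If two $\kappa((s))$-points of the generic fiber are $R$-equivalent, then so are their specializations in the special fiber.
\end{lem}

\begin{proof}
A morphism from $\PP^1_{\kappa((s))}$ to $\mc{Z}$ extends to a surface obtained from $\PP^1_{\kappa[[s]]}$ by repeatedly blowing up closed points. It suffices to see that all $\kappa$-points of the special fiber of this surface are $R$-equivalent. This follows by induction on the number of blow-ups. Indeed, maps from $\PP^1_\kappa$ to the special fiber lift to the next blow-up, and the exceptional curve either is $\PP^1_\kappa$ or has no $\kappa$-point.
\end{proof}

\begin{thm}\label{main}
The family $\mc{Y}\to\A^1$ of Proposition \ref{model} has rationally connected fibers and satisfies (1), (2) and (3) of Theorem \ref{intro1}.
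\end{thm}

\begin{proof}
The Weil restriction of a rational variety is rational. By Theorem \ref{surface}(1), the generic fiber of $R^\circ_0\times_{\PP^2}B\to B$ is therefore rational over $\C(B)$. As $B$ is rational, so is $\mc{Y}_0$. This proves (1), and all fibers are rationally connected by \cite{KMM}. Since $\A^1$ is simply connected, the local systems $H^i(\mc{Y}_t,\mathbb{Z})$ are constant. So (3) follows from the theorem of the fixed part \cite[\S4.1]{De}.

It remains to prove (2). Let $t$ be transcendental over the field generated by $k_0$ and the coefficients chosen in Notation \ref{weil}, and such that $X_t(\C(S))=\emptyset$. This excludes only countably many values. Let $R\to\PP^2$ be a projective variety, defined over $k_0(t)$, whose restriction to $O$ is $R^\circ_t$. It has no rational section, because the $\C(\PP^2)$-points of the Weil restriction of $X_t$ are the $\C(S)$-points of $X_t$.

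\emph{Step 1: a quartic surface.} Let $\Sigma\subset\PP^3$ be the closure of $\{\sigma=0\}$. It is a smooth quartic, hence not uniruled. Set $\kappa:=\C(\Sigma)$ and let $\eta\in\Sigma(\kappa)$ be the tautological point. Apply Lemma \ref{bertini} to $Z=\PP^3$, the plane $Z_0=\{x_3=0\}$, and a projective model of the pull-back of $R$ under $u=(x_1,x_2)$. Since $\sigma$ is generic over a field of definition of these data, we obtain:
\begin{equation}\label{neck}
R\text{ has no $\kappa$-point lying over }u=(x_1(\eta),x_2(\eta)).
\end{equation}

\emph{Step 2: a degeneration.} The number $\varepsilon$ is transcendental over a countable field $k_1$ over which $R$, the coordinates $u$ and the polynomial $\sigma$ are defined. Let $\Omega$ be the field of Puiseux series over $\C$ in one variable. There is a $k_1$-isomorphism of fields $\C\cong\Omega$ taking $\varepsilon$ to this variable. So we may regard $\varepsilon$ as a formal variable, and $\mc{Y}_t$ as a variety over $\Omega$. It contains the open set
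\[Y^\circ:=\{(x,r)\in\A^3\times R^\circ_t\ :\ \sigma(x)+\varepsilon\neq0,\ u(r)=\varphi(x)\}.\]
Let $\mc{Z}\subset\PP^3\times\PP^1\times R\times\Spec\C[[\varepsilon]]$ be the closure of the image of $Y^\circ$ under $(x,r)\mapsto(x,\lambda,r)$, and let $\mc{Z}_0$ be its special fiber. By \eqref{phi}, the points of $\mc{Z}_0$ with $x\in\A^3$ satisfy
\begin{equation}\label{limit}
\sigma(x)=0\ \text{ if }\lambda\neq1,\qquad\text{and}\qquad u(r)=(x_1,x_2)\ \text{ if }\lambda=1.
\end{equation}

Fix $r_0\in R(\C)$ over the origin $u=0$, and a complex point $x'\in\Sigma\cap\A^3$. Since $\varphi$ maps $\Sigma\cap\A^3$ to the origin, $(\eta,r_0)$ and $(x',r_0)$ are $\Omega(\Sigma)$-points of $Y^\circ$. Suppose that $\mc{Y}_t$ is universally $R$-trivial. This property is a birational invariant of smooth projective varieties \cite[Proposition 10]{CTS}. Applying it to a resolution of $\mc{Z}\otimes\Omega$ that is an isomorphism over $Y^\circ$, we find that the two points are $R$-equivalent on $\mc{Z}$ over $\Omega(\Sigma)$. They are then $R$-equivalent over $\kappa((\varepsilon^{1/e}))$ for some $e$. By Lemma \ref{special}, their specializations
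\[(\eta,0,r_0)\quad\text{and}\quad(x',0,r_0)\]
are $R$-equivalent in $\mc{Z}_0(\kappa)$.

\emph{Step 3: the contradiction.} We show that the points of $\mc{Z}_0(\kappa)$ with $x=\eta$ form a union of $R$-equivalence classes. Let $f:\PP^1_\kappa\to\mc{Z}_0\otimes\kappa$ be a morphism with $x(f(0))=\eta$. By \eqref{neck} and \eqref{limit}, we have $\lambda(f(0))\neq1$. So $\lambda\circ f$ is not identically $1$, and \eqref{limit} shows that $x\circ f$ maps $\PP^1_\kappa$ into $\Sigma\otimes\kappa$. Its image passes through the generic point $\eta$ of a surface that is not uniruled. Hence $x\circ f$ is constant, equal to $\eta$.

Since $x'\neq\eta$, this contradicts Step 2. Therefore $\mc{Y}_t$ is not universally $R$-trivial.
\end{proof}

\appendix
\section{Sextic del Pezzo surfaces containing an elliptic curve}\label{app}

By work of Looijenga \cite{Lo} and M\'erindol \cite{Me}, the sextic del Pezzo surfaces with a given hyperplane section of genus one are parametrized by $\PP^1\times\PP^2$. We need the part of this family over $\PP^1\times\PP^1$, together with its local structure, and we construct it directly.

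\begin{note}
Let $E$ be the cubic $\xi_0^3+\xi_1^3+\xi_2^3=3\mu\,\xi_0\xi_1\xi_2$ with $\mu^3\neq0,1$, and take a flex $o$ as origin. Write $\Pic^d:=\Pic^d(E)$, and let $L\in\Pic^6$ be the class of $6o$. Let
\[a:\Pic^3\to P\cong\PP^1\]
be the quotient by the involution $M\mapsto L-M$. It has four branch points. Identify $\Pic^2$ with $E$ by the sum map, and let
\[c:\Pic^2\to P':=\PP^1\]
be the projection to $(\xi_1:\xi_2)$. The three classes in a fiber of $c$ add up to $L$. The discriminant of $c$ is a multiple of $4\mu^3\xi_1^3\xi_2^3-(\xi_1^3+\xi_2^3)^2$, which has six simple zeros. The branch points of $a$ and $c$ are called \emph{critical values}.

Let $G_2$ be a group of translations of $E$ of order two. Let $G_3$ be the group of translations generated by $\mathrm{diag}(1,\zeta,\zeta^2)$, where $\zeta$ is a primitive cube root of unity. The group $G:=G_2\times G_3$ fixes $L$. The subgroup $G_2$ acts trivially on $\Pic^2$ and faithfully on $P$. The subgroup $G_3$ acts trivially on $\Pic^3$ and faithfully on $P'$.
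\end{note}

\begin{prop}\label{family}
There are a smooth projective fourfold $X$ with an action of $G$ and a flat equivariant morphism $(z,w):X\to P\times P'$, whose fibers are sextic del Pezzo surfaces with at most nodes, such that the following hold.
\begin{enumerate}
\item The fiber over $(z,w)$ has one node for each of $z,w$ that is a critical value, and no other singular point. At the node attached to $z$, respectively $w$, the morphism is given in analytic coordinates on $X$, $P$ and $P'$ by
\[(y_1^2+y_2^2+y_3^2,\ y_4),\qquad\text{respectively}\qquad(y_4,\ y_1^2+y_2^2+y_3^2).\]
\item The fourfold $X$ contains $E\times P\times P'$ equivariantly, as a divisor that is anticanonical on each fiber. Its normal bundle has degree $-1$ on the lines $\{e\}\times P\times\{w\}$ and $\{e\}\times\{z\}\times P'$.
\item For $M\in\Pic^3$ and $F\in\Pic^2$ with $a(M)$ and $c(F)$ non-critical, there are morphisms
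\[z^{-1}(a(M))\to|M|^\vee\quad\text{and}\quad w^{-1}(c(F))\to|F|^\vee,\]
depending algebraically and $G$-equivariantly on $M$ and $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U\subset\Pic^2$ be the complement of the ramification points of $c$. The map $U\to P'$ is \'etale and surjective. We build the family over $P\times U$ and then descend it.

\emph{The quadrics.} For $F\in U$, let $F_1,F_2$ be the other two points of its fiber under $c$. They differ from $F$, and $F_1+F_2=L-F$. Embed $E$ in $\PP^3=|L-F|^\vee$. The lines spanned by the divisors of a pencil $|F'|$ of degree two sweep out a quadric containing $E$. This identifies the pencil of quadrics containing $E$ with the quotient of $\Pic^2$ by $F'\mapsto L-F-F'$. The four branch points are the simple zeros of the discriminant of this pencil. They correspond to cones with vertex outside $E$.

Let $Q_F$ be the quadric attached to $\{F_1,F_2\}$. Its lines cut out on $E$ the pencils $|F_1|$ and $|F_2|$. It is a cone exactly when $F_1=F_2$, that is, when $w=c(F)$ is critical. Near such a point its discriminant is, up to a unit, the square of the difference of $F_1$ and $F_2$ in a local coordinate. This vanishes to order one in $w$, since $c$ is simply branched. So the total space $\mc{Q}\to U$ of these quadrics is smooth, and $w$ has a non-degenerate critical point at each vertex.

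\emph{The blow-up.} To $z=a(M)$ and $F\in U$ we attach the divisor $q+q'\in|L-2F|$ on $E=\Pic^1$, where
\[q:=M-F,\qquad q':=L-M-F.\]
These divisors form a smooth subvariety of codimension two in $P\times\mc{Q}$, isomorphic to $\Pic^3\times U$ and disjoint from the vertices. Let $X_U\to P\times U$ be its blow-up.

Where $q\neq q'$, the center is \'etale over $P\times U$, and the blow-up creates no singular point in the fibers. Near a point where $q=q'$, the value $z$ is critical. There are local coordinates $z,w,v,y$ on $P\times\mc{Q}$ in which the center is $\{y=0,\ z=v^2\}$. In one chart of the blow-up we have $y=(v^2-z)y''$, and the map to $P\times U$ is smooth. In the other chart $z=v^2-yy'$, and $v,y,y',w$ are coordinates. This proves (1) for $X_U$.

The line spanned by $q+q'$ does not lie in $Q_F$, because $L-2F=F_1+F_2-F$ differs from $F_1$ and $F_2$. So it meets $Q_F$ exactly in the scheme $q+q'$. The planes through this line cut out the pencil $|F|$ on $E$. Hence the fiber of $X_U$ is the closure in $Q_F\times|F|^\vee$ of the graph of the projection from this line. Its anticanonical bundle is the restriction of $\mo(1,1)$, which is ample of degree six. The strict transform of $E$ is an anticanonical divisor.

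\emph{Descent.} Suppose that $w$ is not critical. Then $Q_F=|F_1|^\vee\times|F_2|^\vee$. As $z$ varies, the fibers run through the divisors of type $(1,1,1)$ in
\[|F_1|^\vee\times|F_2|^\vee\times|F|^\vee\]
that contain $E$. Indeed, the kernel of $H^0(L-F)\otimes H^0(F)\to H^0(L)$ is $H^0(L-2F)$. This pencil of divisors is symmetric in $F_1,F_2,F$. So is its parametrization by $P$. To see this, note that a smooth member has exactly two contractions to a plane, given by the projections from $q'$ and from $q$, and that these restrict on $E$ to the embeddings by $M$ and by $L-M$.

The complement of the diagonal in $U\times_{P'}U$ lies over the non-critical values. So the symmetry is a descent datum for $X_U$ and its anticanonical divisor. It is effective, because the anticanonical bundle is relatively ample. We obtain $X\supset E\times P\times P'$, satisfying (1). The construction is canonical, so $G$ acts.

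\emph{The morphisms and the normal bundle.} The projections from $q'$ and from the line spanned by $q+q'$ give the morphisms in (3). They are compatible with the descent datum, by the description just given.

Fix $w$. A point $e\in E$ lies on exactly one of the divisors $q+q'$ of the pencil $|L-2F|$. So the blow-up lowers the degree of the normal bundle along $\{e\}\times P\times\{w\}$ from $0$ to $-1$.

Now fix a non-critical $z=a(M)$. The morphism $z^{-1}(a(M))\to|M|^\vee\times P'$ is birational on every fiber over $P'$. Over a non-critical $w$, it is the blow-up of the three points $M-F$ of $E$, for $F\in c^{-1}(w)$. Over the non-critical part of $P'$, it is therefore the blow-up of the curve
\[C:=\{(M-F,\,c(F)):F\in\Pic^2\}\subset E\times P'.\]
For general $e\in E$, it is an isomorphism near the six points $(e,w)$ with $w$ critical. Moreover, $\{e\}\times P'$ meets $C$ in a single point, transversally in $E\times P'$. So the degree of the normal bundle along this line again drops from $0$ to $-1$. This completes the proof of (2).
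\end{proof}

\end{document}
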